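\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\op}{\operatorname}
\newcommand{\Ham}{\op{Ham}_c}
\renewcommand{\epsilon}{\varepsilon}

\title{A necessary and sufficient condition for symplectic embeddings of convex toric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
ECH capacities and their refinement by Hutchings give necessary conditions for one four-dimensional convex toric domain to symplectically embed into another. This paper gives a condition which is both necessary and sufficient. Each domain determines two twist maps of the disk. We show that, up to arbitrarily small rescaling, an embedding exists if and only if a twist map of the domain is conjugate to a map which lies below a twist map of the target, in the order defined by nonnegative Hamiltonians. It follows that Lagrangian link spectral invariants obstruct embeddings, and we obtain explicit inequalities between the horizontal slices of the two moment images. We use these to show that two convex toric domains which embed into each other in this sense are equal up to exchanging coordinates. We also show that embeddings can be added to each other, and we give a sufficient condition for embeddings of long domains which matches the new obstructions when the domain is a polydisk.
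\end{abstract}

\section{Introduction}

\subsection{Some previous results}

We study symplectic embeddings between the following subsets of $\C^2$, with its standard symplectic form.

\begin{definition}
A {\em profile\/} is a nonincreasing function $F:[0,\infty)\to[0,\infty)$, continuous at $0$ and continuous from the left, which is positive on $[0,w)$ and zero on $(w,\infty)$ for some $0<w<\infty$. We call $w=w(F)$ the {\em width\/} of $F$. The corresponding {\em monotone toric domain\/} is
\[
X_F=\left\{z\in\C^2\;\big|\;\pi|z_2|^2\le w,\;\;\pi|z_1|^2\le F(\pi|z_2|^2)\right\}.
\]
It is a {\em convex toric domain\/} if $F$ is concave on $[0,w]$. We write $F^\top$ for the profile of the domain obtained from $X_F$ by exchanging $z_1$ and $z_2$.
\end{definition}

Thus $F(r)$ is the length of the horizontal slice of the moment image at height $r$, and $w(F^\top)=F(0)$. The polydisk $P(a,b)$ has $F=a$ on $[0,b]$, and the ellipsoid $E(a,b)$ has $F(r)=a(1-r/b)$ on $[0,b]$.

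Let $\lambda X$ denote the dilate of $X$ in which areas are multiplied by $\lambda$. We say that $X$ {\em almost embeds\/} into $X'$ if $X$ symplectically embeds into $\lambda X'$ for every $\lambda>1$. For monotone toric domains, this holds whenever $\op{int}(X)$ symplectically embeds into $X'$.

ECH capacities \cite{qech} decide when an ellipsoid almost embeds into an ellipsoid, by McDuff \cite{mcd}. They also decide when a concave toric domain almost embeds into a convex one, by Cristofaro-Gardiner \cite{dcg}. They do not suffice when the domain is convex, as Hind-Lisi \cite{hl} showed for embeddings of $P(2,1)$ into a ball. Hutchings \cite{beyond} extracted from embedded contact homology a finer necessary condition for embedding one convex toric domain into another. His criterion has been extended and applied in \cite{choi,cn,dnnwy,mst,coyne}, and it is sharp in a number of special families. To our knowledge, no necessary and sufficient condition for general convex toric domains was known.

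\subsection{Some new results}

Our main result, Theorem~\ref{thm:main} below, is such a condition. It says that the four-dimensional embedding problem is equivalent to a problem about area-preserving maps of the disk. We first describe some consequences which can be stated without any preparation.

The first is a family of obstructions which can be read directly from the moment images.

\begin{theorem}
\label{thm:rows}
Suppose that a convex toric domain $X_H$ almost embeds into a monotone toric domain $X_F$. Then after possibly replacing $H$ by $H^\top$, we have $w(H)\le w(F)$, and
\begin{equation}
\label{eqn:rows}
\sum_{j=0}^{k-1}H(u+jv)\le\sum_{j=0}^{k-1}F(u+jv)
\end{equation}
for all $k\ge1$ and $u\ge v>0$ such that $2u+(k-1)v>w(F)$.
\end{theorem}

Setting $k=1$, or letting $v\to0$, we obtain:

\begin{corollary}
\label{cor:tails}
With $H$ as in the conclusion of Theorem~\ref{thm:rows}:
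\begin{description}
\item{(a)} $H(u)\le F(u)$ for all $u>w(F)/2$.
\item{(b)} $\int_u^\infty H\le\int_u^\infty F$ for all $u\ge0$.
\end{description}
\end{corollary}

Part (b) for $u=0$ is the volume constraint. In general it says that the area of the moment image above {\em every\/} horizontal line can only increase. This is enough to tell all convex toric domains apart, which ECH capacities cannot do, since they agree on $P(1,1)$ and $E(1,2)$.

\begin{theorem}
\label{thm:recognize}
If each of two convex toric domains $X_H$ and $X_F$ almost embeds into the other, then $F=H$ or $F=H^\top$. In particular this holds if their interiors are symplectomorphic.
\end{theorem}

The last sentence was obtained for certain convex toric domains by Hutchings; see the discussion in \cite[\S1.2]{cmm}. Theorem~\ref{thm:recognize} requires no smoothness or genericity.

Part (a) gives sharp results for narrow targets.

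\begin{corollary}
\label{cor:inclusion}
Let $a\ge1$ and $w(F)<2$. Then $P(a,1)$ almost embeds into $X_F$ if and only if $X_F$ contains $P(a,1)$ or $P(1,a)$. In particular, for all real $b\ge a$, the polydisk $P(a,1)$ embeds into $E(bc,c)$ if and only if $a+b\le bc$.
\end{corollary}

For $a\le2$, results of this kind were proved for integer $b$ in \cite[Thm.\ 1.5]{beyond} and for half-integer $b$ in \cite{dnnwy}. See \cite{hk} for related constraints on Lagrangian tori.

Because our criterion is also sufficient, it produces new embeddings from old ones. Call a profile $F$ {\em integral\/} if it is affine with integer slope on $[0,w(F)]$. Examples are the profiles of polydisks, balls, and the ellipsoids $E(nc,c)$ with $n$ a positive integer.

\begin{theorem}
\label{thm:add}
Suppose that a convex toric domain $X_H$ almost embeds into $X_F$, where $F$ is integral and $H(0)>w(F)$. Then $X_{H+G}$ almost embeds into $X_{F+G}$ for every profile $G$.
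\end{theorem}

Thus if $(H_1,F_1)$ and $(H_2,F_2)$ both satisfy these hypotheses, then $X_{H_1+H_2}$ almost embeds into $X_{F_1+F_2}$, no matter how the two given embeddings were constructed.

Finally, we consider long domains. Say that $H$ {\em stably embeds\/} into $F$ if for each $\lambda>1$, the domain $X_{TH}$ embeds into $\lambda X_{TF}$ for all sufficiently large $T$. Let $\nu_F$ be the measure on $(0,\infty)$ with $\nu_F([r,\infty))=F(r)$.

\begin{theorem}
\label{thm:long}
Let $H$ and $F$ be profiles.
\begin{description}
\item{(a)} If $X_H$ is convex and $H$ stably embeds into $F$, then the inequalities \eqref{eqn:rows} hold for $H$ itself.
\item{(b)} Suppose that $\int g\,d\nu_H\le\int g\,d\nu_F$ for every $g:[0,\infty)\to[0,\infty)$ satisfying $g(r+s)\ge g(r)+g(s)$. Then $H$ stably embeds into $F$.
\item{(c)} The profile of $P(a,1)$ stably embeds into $F$ if and only if $a\le\sum_{j\ge1}F(j)$.
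\end{description}
\end{theorem}

\subsection{Positive isotopies of the disk}

We now state the criterion. Let $D(r)\subset\C$ be the open round disk of area $r$ centered at $0$, with area form $\sigma$. A {\em Hamiltonian\/} on such a disk $D$ is a smooth compactly supported function $K:\R/\Z\times D\to\R$. Its vector field is defined by $\imath_{X_K}\sigma=dK_t$, its flow is denoted by $\phi_K^t$, and $\phi_K=\phi_K^1$. The maps $\phi_K$ form the group $\Ham(D)$. For $\phi,\psi\in\Ham(D)$, write
\[
\phi\ge\psi\quad\Longleftrightarrow\quad\phi\psi^{-1}=\phi_K\mbox{ for some Hamiltonian $K\ge0$ on $D$}.
\]

We regard a function of $r\ge0$ as a function of $z\in\C$ by setting $r=\pi|z|^2$, and call it {\em radial\/}. A profile is not smooth, so we approximate it from above. A {\em majorant\/} of $F$ is a smooth, nonincreasing, compactly supported radial function $A$ with $A>F$ on $[0,w(F)]$.

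\begin{definition}
\label{def:order}
We write $H\preceq F$ if for every majorant $A$ of $F$ and every round disk $D$ containing its support, there exist a majorant $B$ of $H$ supported in $D$, and $g\in\Ham(D)$, such that
\begin{equation}
\label{eqn:order}
\phi_A\ge g\phi_Bg^{-1}\quad\mbox{in $\Ham(D)$}.
\end{equation}
\end{definition}

\begin{theorem}
\label{thm:main}
Let $X_H$ be a convex toric domain and let $X_F$ be a monotone toric domain. Then $X_H$ almost embeds into $X_F$ if and only if
\[
H\preceq F\quad\mbox{or}\quad H^\top\preceq F.
\]
The ``if'' part holds for every profile $H$.
\end{theorem}

\begin{remark}
The theorem also computes Hofer norms. Suppose that $X_H$ is convex and $w(H)\le w<H(0)$. For $\epsilon>0$, take the infimum of $\max K$ over Hamiltonians $K$ on $D(w+\epsilon)$ such that $\phi_K=\phi_B$ for a majorant $B$ of $H$. We show in \S\ref{sec:add} that as $\epsilon\to0$, this converges to the infimum of those $s$ for which $X_H$ almost embeds into $P(s,w)$. When $X_H$ is an ellipsoid, this positive Hofer norm is therefore determined by ECH capacities, by \cite{dcg}.
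\end{remark}

\begin{remark}
Theorem~\ref{thm:main} is not an algorithm. In particular it does not give a formula for the smallest ball into which a given polydisk embeds. We also do not know which of the conditions in Theorem~\ref{thm:long}(a) and (b), if either, characterizes stable embeddings in general.
\end{remark}

The ``if'' part of Theorem~\ref{thm:main} is essentially due to Edtmair \cite{edt}, who used the Gromov-McDuff theorem to turn positive Hamiltonians into embeddings. The relation between embeddings and the regions under graphs of Hamiltonians goes back to Lalonde-McDuff \cite{lm}.

The new content is the converse, which says that every embedding can be made to respect a fibration. We compactify the target to a sphere bundle over a disk. By stretching the neck, as in Hofer-Wysocki-Zehnder \cite{hwz98}, we find a symplectic sphere which meets the embedded domain exactly in one of its two coordinate disks. This step is close to the ``anchors'' of \cite{hrwy}. The key observation is that a thin neighborhood of this sphere can be spread out over the whole domain by a diffeomorphism which is far from symplectic, but which keeps the nearby spheres symplectic. These spheres extend to a new fibration of the target. Its curvature is positive, and integrating the curvature as in \cite{pol} gives \eqref{eqn:order}.

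In \S\ref{sec:applying} we deduce the applications from Theorem~\ref{thm:main}. In \S\ref{sec:review} we collect the known results needed to prove it. The ``if'' part is proved in \S\ref{sec:if}. We construct the sphere in \S\ref{sec:sphere} and complete the proof in \S\ref{sec:prove}.

\section{Applying the main theorem}
\label{sec:applying}

\subsection{Properties of the order}

We will use the following standard facts. The group $\Ham(D)$ contains every compactly supported area-preserving diffeomorphism of $D$, and it is contractible. Every symplectic embedding into $D$ of a closed round subdisk of $D$ extends to an element of $\Ham(D)$. Radial Hamiltonians satisfy $\phi_{A+A'}=\phi_A\phi_{A'}$.

\begin{lemma}
\label{lem:order}
The relation $\ge$ is transitive and is preserved by left and right multiplication. Moreover $\phi\ge\phi_K$ if and only if $\phi=\phi_{K'}$ for some $K'\ge K$, and likewise with both inequalities reversed.
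\end{lemma}

\begin{proof}
The maps generated by nonnegative Hamiltonians are closed under products and conjugation, which gives the first sentence. The path $\phi_K^t\phi_Z^t$ is generated by $K_t+Z_t\circ(\phi_K^t)^{-1}$. This is periodic in $t$ if $Z$ vanishes near $t=0$, which we can arrange by reparametrizing. Conversely, $(\phi_K^t)^{-1}\phi_{K'}^t$ is generated by $(K'_t-K_t)\circ\phi_K^t$. These two formulas give the second sentence.
\end{proof}

The sets $\lambda X_F$ for $\lambda>1$ form a neighborhood basis of $X_F$. Hence there are majorants $A_n$ decreasing pointwise to $F$, supported in disks $D_n$ which shrink to $\overline{D(w(F))}$, such that any pair $(A,D)$ in Definition~\ref{def:order} satisfies $A\ge A_n$ and $D\supset D_n$ for large $n$. By Lemma~\ref{lem:order}, it is enough to check \eqref{eqn:order} for infinitely many of the pairs $(A_n,D_n)$. Note also that $H\preceq F$ implies $w(H)\le w(F)$.

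\subsection{The inequalities between slices}

We use the link spectral invariants of Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini, and Smith; see also Polterovich-Shelukhin \cite{ps}. Here is the special case that we need.

\begin{theorem}
\label{thm:link}
(from \cite[Thm.\ 1.13]{link})
Let $L_0,\ldots,L_{k-1}$ be disjoint circles which cut a symplectic two-sphere into two disks of area $u$ and $k-1$ annuli of area $v$, where $u\ge v>0$. Then there is a real-valued function $c$ on time-dependent Hamiltonians on the sphere such that:
\begin{itemize}
\item If $K\le K'$ then $c(K)\le c(K')$.
\item $c(K)$ depends only on the homotopy class rel endpoints of the flow of $K$ and on the mean value of $K$.
\item If $K\#K'$ generates the composition of the flows, then $c(K\#K')\le c(K)+c(K')$.
\item If $K$ is equal to the constant $s_j$ on $L_j$, then $c(K)=\frac1k\sum_js_j$.
\end{itemize}
\end{theorem}

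\begin{proof}[Proof of Theorem~\ref{thm:rows}.]
By Theorem~\ref{thm:main} we can assume that $H\preceq F$. Given $k,u,v$, let $D$ be the disk of area $2u+(k-1)v$. Regard $D$ as the complement of a point in a sphere, and let $L_j=\partial D(u+jv)$. Since $\Ham(D)$ is contractible and the Calabi invariant $\int K\,dt\wedge\sigma$ depends only on $\phi_K$, the function $c$ descends to $\Ham(D)$. It is subadditive, and it is monotone by Lemma~\ref{lem:order}.

Let $A$ be a majorant of $F$ supported in $D$, and take $B$ and $g$ as in \eqref{eqn:order}. Then $g^{-1}\phi_A^ng\ge\phi_B^n$ for each $n\ge1$, so
\[
\frac nk\sum_jB(u+jv)=c(\phi_B^n)\le c(g^{-1})+c(g)+\frac nk\sum_jA(u+jv).
\]
Divide by $n$ and let $n\to\infty$. Since $B\ge H$, and $A$ can be made to decrease to $F$, we obtain \eqref{eqn:rows}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recognize}.]
Consider the four symbols $H,H^\top,F,F^\top$, and attach to each symbol $G$ the function $u\mapsto\int_u^\infty G$. By Corollary~\ref{cor:tails}(b), we can assign to each symbol one of the two symbols of the other domain, whose function is pointwise no larger. This assignment has a periodic orbit. The orbit contains symbols of both domains, and all of its functions are equal. Since profiles are continuous from the left, the corresponding profiles are equal.
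\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inclusion}.]
Suppose that $P(a,1)$ almost embeds into $X_F$. Apply Corollary~\ref{cor:tails}(a) with $u=1$, or with $u=a$ if $H$ was replaced by $H^\top$. This gives $a\le F(1)$ or $1\le F(a)$, which is one of the two inclusions.

Now let $X_F=E(bc,c)$ with $b\ge a$. If $a+b\le bc$, then $P(a,1)\subset X_F$. Otherwise $c<2$, so an embedding would force the other inclusion, namely $1+ab\le bc$. This is impossible because $1+ab\ge a+b$.
\end{proof}

\subsection{Adding embeddings}
\label{sec:add}

\begin{proof}[Proof of Theorem~\ref{thm:add}.]
Since $w(H^\top)>w(F)$, Theorem~\ref{thm:main} gives $H\preceq F$. It is enough to show that $H+G\preceq F+G$.

Let $A$ be a majorant of $F+G$ supported in $D$. Choose majorants $A_1$ of $F$ and $A_2$ of $G$ with $A_1+A_2\le A$. Since $F$ is integral, we can arrange that $A_1$ is positive and affine with integer slope on a disk $D_1\subset D$ of area greater than $w(F)$. Then $\phi_{A_1}$ is the identity on $D_1$, so it commutes with $\Ham(D_1)$. Choose a majorant $A_0\le A_1$ of $F$ supported in $D_1$. There exist a majorant $B$ of $H$ and $g\in\Ham(D_1)$ with $\phi_{A_0}\ge g\phi_Bg^{-1}$. Therefore
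\[
\phi_{A_1}=g^{-1}\phi_{A_1}g\ge g^{-1}\phi_{A_0}g\ge\phi_B.
\]
It follows that $\phi_A\ge\phi_{A_1}\phi_{A_2}\ge\phi_{B+A_2}$, and $B+A_2$ is a majorant of $H+G$.
\end{proof}

We now justify the remark about Hofer norms. Let $F$ be the profile of $P(s,w)$. Since $H(0)>w$, the domain $X_H$ almost embeds into $X_F$ if and only if $H\preceq F$. If $H\preceq F$, choose a majorant $A\le s+\epsilon$ supported in $D(w+\epsilon)$. Then $\phi_B\le\phi_{A\circ g}$ for some $B$ and $g$, so by Lemma~\ref{lem:order} we have $\phi_B=\phi_K$ with $K\le s+\epsilon$. Conversely, every majorant $A$ of $F$ is at least $s+\epsilon$ on $D(w+\epsilon)$ for small $\epsilon$. If $\phi_B=\phi_K$ for a Hamiltonian $K\le s+\epsilon$ on this disk, then $K\le A$, so $\phi_A\ge\phi_B$.

\subsection{Long domains}

The proof of Theorem~\ref{thm:long}(b) combines linear programming duality for the cutting stock problem, cf.\ \cite{fs}, with Sikorav's observation \cite{sik} that conjugation has bounded cost in Hofer geometry. For a related use of Sikorav's idea see \cite{bfps}. We will use Proposition~\ref{prop:if}, which is a quantitative form of the ``if'' part of Theorem~\ref{thm:main}.

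\begin{proof}[Proof of Theorem~\ref{thm:long}.]
Write $w=w(F)$.

(a) Fix $\lambda>1$. The domain $\lambda X_{TF}$ has profile $r\mapsto\lambda TF(r/\lambda)$. For large $T$ the width of $(TH)^\top$ exceeds $\lambda w$, so Theorem~\ref{thm:rows} applies to $TH$ itself. Divide \eqref{eqn:rows} by $T$ and let $\lambda\to1$, using the left continuity of $F$.

(b) Fix $\lambda>1$ and let $\kappa=\lambda^{1/6}$. We proceed in three steps.

{\em Step 1.\/} We discretize the hypothesis. For $\epsilon>0$ and positive integers $i,j$, set
\[
a_i=\nu_H\big(((i-1)\epsilon,i\epsilon]\big),\qquad b_j=\kappa\,\nu_F\big(\{r\mid\lfloor\kappa r/\epsilon\rfloor=j\}\big).
\]
We claim that if $\epsilon$ is small, then every superadditive function $\gamma:\Z_{\ge0}\to[0,\infty)$ satisfies
\begin{equation}
\label{eqn:discrete}
\sum_ia_i\gamma(i)\le\sum_jb_j\gamma(j).
\end{equation}
Note that $\gamma$ is nondecreasing and that $g(r)=\gamma(\lfloor\kappa r/\epsilon\rfloor)$ is superadditive. Let $i_0=\lceil1/(\kappa-1)\rceil$. If $r>i_0\epsilon$, then $\lceil r/\epsilon\rceil\le\lfloor\kappa r/\epsilon\rfloor$. So the hypothesis gives
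\[
\sum_ia_i\gamma(i)\le H(0)\gamma(i_0)+\int g\,d\nu_F.
\]
On the other hand,
\[
\int g\,d\nu_F\ge F(w/2)\left\lfloor\frac{w}{2i_0\epsilon}\right\rfloor\gamma(i_0).
\]
Hence for small $\epsilon$, independently of $\gamma$, the left side of \eqref{eqn:discrete} is at most $\kappa\int g\,d\nu_F$, which is the right side.

{\em Step 2.\/} A {\em pattern\/} is a tuple $P=(j;i_1,\ldots,i_m)$ of positive integers with $i_1+\cdots+i_m\le j\le\kappa w/\epsilon$. We claim that there are weights $x_P\ge0$ with two properties. The patterns with first entry $j$ have total weight at most $b_j$. Each $i$ occurs among the remaining entries with total weight at least $a_i$, counted with multiplicity.

If not, then Farkas' lemma gives numbers $y_i\ge0$, almost all zero, such that $\sum_ia_iy_i>\sum_jb_j\gamma(j)$, where
\[
\gamma(j)=\max\{y_{i_1}+\cdots+y_{i_m}\mid m\ge0,\;i_1+\cdots+i_m\le j\}.
\]
This $\gamma$ is superadditive and $\gamma(i)\ge y_i$, contradicting \eqref{eqn:discrete}.

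{\em Step 3.\/} Let $D_0=D(\kappa^3w)$ and $D=D(\kappa^4w)$. Choose smooth nonincreasing radial functions with values in $[0,1]$ as follows:
\begin{itemize}
\item $\alpha_i$ is $1$ on $D(i\epsilon)$ and is supported in $D(\kappa i\epsilon)$.
\item $\beta_j$ is $1$ on $D(\kappa j\epsilon)$ and is supported in $D(\kappa^2j\epsilon)$.
\item $\chi$ is $1$ on $D_0$ and is supported in $D$.
\end{itemize}
For each pattern $P$ there are maps $g_{P,l}\in\Ham(D_0)$ which take the supports of the functions $\alpha_{i_l}$ to disjoint subsets of $D(\kappa j\epsilon)$. By Lemma~\ref{lem:order}, for all $t\ge0$ we have
\begin{equation}
\label{eqn:pattern}
\phi_{t\beta_j}\ge\prod_lg_{P,l}\,\phi_{t\alpha_{i_l}}\,g_{P,l}^{-1}.
\end{equation}

The map $\zeta=\phi_{C\chi}$ commutes with $\Ham(D_0)$. If $C$ is large, then $\zeta g^{\pm1}\ge\op{id}$ for each of the finitely many maps $g=g_{P,l}$. Thus for every $\phi\in\Ham(D_0)$,
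\[
\zeta^2g\phi g^{-1}=(\zeta g)\,\phi\,(\zeta g^{-1})\ge\phi.
\]
Multiply the inequalities \eqref{eqn:pattern} with $t=Tx_P$, and remove the conjugations in this way. We obtain $\phi_A\ge\phi_B$, where
\[
A=T\sum_jb_j\beta_j+C'\chi,\qquad B=T\sum_ia_i\alpha_i\ge TH,
\]
and $C'$ does not depend on $T$.

Now $\sum_jb_j\beta_j(r)\le\kappa F(r/\kappa^3)$, and $F(r/\kappa^5)\ge F(w/\kappa)>0$ on $\overline D$. So for large $T$ we have $A(r)\le\kappa^5TF(r/\kappa^5)$ on $\overline D$. By Proposition~\ref{prop:if}, $X_{TH}$ embeds into the neighborhood $\lambda X_{TF}$ of $\kappa^5X_{TF}$.

(c) Necessity follows from (a) with $u=v=1$ and $k$ large. For sufficiency, a superadditive $g\ge0$ satisfies $g(r)\ge g(1)\lfloor r\rfloor$. Hence $\int g\,d\nu_F\ge g(1)\sum_{j\ge1}F(j)\ge ag(1)$, and (b) applies.
\end{proof}

\section{Review of some known results}
\label{sec:review}

The proof of Theorem~\ref{thm:main} uses two theorems of Gromov and McDuff.

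\begin{theorem}
\label{thm:gm}
(special case of \cite[Thm.\ 9.4.2]{ms})
Let $V,V'\subset\C^2$ be compact sets with $V'$ star-shaped, and let $\Psi:\C^2\setminus V\to\C^2\setminus V'$ be a symplectomorphism. Then for every open neighborhood $U$ of $V$, there is a symplectomorphism of $\C^2$ which agrees with $\Psi$ outside $U$.
\end{theorem}

\begin{theorem}
\label{thm:fibration}
(\cite{gromov,mcd90}, see also \cite[\S9.4]{ms})
Let $S'$ and $S$ be symplectic two-spheres such that the area of $S'$ is an integer multiple of the area of $S$. Then for every compatible almost complex structure $J$ on $S'\times S$, the $J$-holomorphic spheres in the class $[\op{pt}\times S]$ are embedded, and they are the fibers of a smooth fibration of $S'\times S$ over a sphere.
\end{theorem}

The assumption on areas ensures that this class has minimal positive area, so that no bubbling can occur.

We also need information about Reeb orbits. This is the only place where convexity is used. Below, $CZ$ is the Conley-Zehnder index with respect to the global trivialization of the contact structure on $S^3$, and Reeb orbits may be multiply covered.

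\begin{lemma}
\label{lem:reeb}
Let $X_H$ be a convex toric domain, let $U$ be a neighborhood of it, and let $L>0$. Then there is a compact star-shaped domain $Z\subset U$, with smooth boundary $Y$ and with $X_H\subset\op{int}(Z)$, such that:
\begin{itemize}
\item The standard contact form $\lambda_Y$ on $Y$ is nondegenerate.
\item The circles $\gamma_i=Y\cap\{z_i=0\}$ are Reeb orbits.
\item Every Reeb orbit of action less than $L$ has $CZ\ge3$, with equality only for the simple orbits $\gamma_1$ and $\gamma_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply the construction in the proof of \cite[Lem.\ 5.4]{beyond} to a slightly larger smooth convex toric domain. It gives a nondegenerate perturbation whose embedded orbits of action less than $L$ are as follows. There are two elliptic orbits $e_{1,0}$ and $e_{0,1}$, which are the circles in the coordinate planes. There are also elliptic orbits $e_{a,b}$ and positive hyperbolic orbits $h_{a,b}$ with $a,b\ge1$. The calculation of $c_\tau$ and $CZ_\tau$ in that proof shows that, for covers of action less than $L$,
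\[
CZ(e_{a,b}^k)=2k(a+b)+1,\qquad CZ(h_{a,b}^k)=2k(a+b).\qedhere
\]
\end{proof}

\section{From positive isotopies to embeddings}
\label{sec:if}

Write $z_1=\sqrt{s/\pi}\,e^{2\pi it}$ and $z_2=p$, so that the symplectic form is $ds\wedge dt+\sigma$. The characteristic foliation of a graph $\{s=K(t,p)\}$ is then directed by $\partial_t+X_K$. For a Hamiltonian $K\ge0$ on $D$ and $\eta\ge0$, define
\[
V_K(\eta)=\{p\in\overline D,\;s\le K(t,p)+\eta\}\subset\C^2.
\]

\begin{proposition}
\label{prop:if}
(cf.\ \cite{edt})
Let $A,B\ge0$ be radial Hamiltonians on $D$, with $A$ nonincreasing. Suppose that $\phi_A\ge g\phi_Bg^{-1}$ for some $g\in\Ham(D)$. Then $V_B(0)$ symplectically embeds into every neighborhood of $V_A(0)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:order}, $\phi_A=\phi_K$ for some $K\ge B\circ g^{-1}$. The map $\op{id}\times g$ embeds $V_B(0)$ into $V_K(\eta)$ for every $\eta>0$.

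The map
\[
\Theta_K(s,t,p)=\left(s+K_t(\phi_K^t(p)),\;t,\;\phi_K^t(p)\right)
\]
preserves $ds\wedge dt+\sigma$ on $\R\times\R\times\C$, and so does $\Theta_A$. Let $\psi_t=\phi_A^t(\phi_K^t)^{-1}$. Then
\[
\Psi(s,t,p)=\Theta_A\Theta_K^{-1}(s,t,p)=\left(s-K_t(p)+A(\psi_t(p)),\;t,\;\psi_t(p)\right).
\]
Since $\phi_A=\phi_K$, the family $\psi_t$ is $1$-periodic. Also $\Psi$ is the identity when $p$ lies outside a compact subset of $D$. Thus $\Psi$ defines a symplectomorphism
\[
\C^2\setminus V_K(\eta)\longrightarrow\C^2\setminus V_A(\eta).
\]

Let $D'$ be a slightly larger disk, let $U_K=\{p\in D',\;s<K+2\eta\}$, and define $U_A$ in the same way. Then $\Psi$ maps the complement of $U_K$ onto the complement of $U_A$. The set $V_A(\eta)$ is star-shaped, so Theorem~\ref{thm:gm} gives a symplectomorphism of $\C^2$ taking $U_K$ onto $U_A$. For suitable $\eta$ and $D'$, the set $U_A$ lies in any given neighborhood of $V_A(0)$.
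\end{proof}

This proves the ``if'' part of Theorem~\ref{thm:main}. Indeed, suppose that $H\preceq F$ and let $\lambda>1$. Choose $(A,D)$ so that $V_A(0)\subset\op{int}(\lambda X_F)$. If $B$ is as in \eqref{eqn:order}, then $X_H\subset V_B(0)$, so $X_H$ embeds into $\lambda X_F$. The same argument applies to $H^\top$, and $X_{H^\top}$ is symplectomorphic to $X_H$.

\section{A sphere through a coordinate disk}
\label{sec:sphere}

\subsection{Compactifying the target}
\label{sec:setup}

Let $A_0\ge0$ be a radial Hamiltonian on a disk $D_1$, and let $\eta>0$. Compactify $D_1$ to a symplectic sphere $S=D_1\cup\{\infty\}$ of the same area. Compactify a round disk of area greater than $\max A_0+\eta$ to a sphere $S'$ whose area is an integer multiple of that of $S$. Fix compatible complex structures on both spheres. Let $M=S'\times S$, with product symplectic form $\omega$, and define
\[
N=\{(x,p)\in M\mid\pi|x|^2\le A_0(p)+\eta\},\qquad\Sigma=S'\times\{\infty\}.
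\]
Then $N\setminus\Sigma$ is a subset of $\C^2$, and $H_2(N)$ is generated by the class $[S]$ of $\op{pt}\times S$.

The boundary of $N$ is foliated by the spheres
\[
R_t=\partial N\cap\{\arg x=2\pi t\},\qquad t\in\R/\Z.
\]
The coordinate $p$ identifies each $R_t$ symplectically with $S$. In this coordinate, the return map of the characteristic foliation of $\partial N$ on $R_0$ is $\phi_{A_0}$.

Call an $\omega$-compatible almost complex structure {\em adapted\/} if it is the product structure near $\Sigma$ and each $R_t$ is holomorphic. These requirements are consistent, because near $\Sigma$ each $R_t$ is a fiber of $M\to S'$.

Let $J$ be an adapted structure on $M$. Each fiber of the fibration in Theorem~\ref{thm:fibration} meets $\Sigma$ once and transversely, by positivity of intersections. So we can regard the fibration as a map $\Pi:M\to S'$ with $\Pi(x,\infty)=x$. The spheres $R_t$ are fibers, and hence
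\[
N=\Pi^{-1}(\Delta),\qquad\Delta=\{\pi|x|^2\le\eta\}.
\]

\subsection{Stretching the neck}

\begin{proposition}
\label{prop:sphere}
Suppose that a neighborhood of a convex toric domain $X_H$ is symplectically embedded in $\op{int}(N)\setminus\Sigma$, and use $z_1,z_2$ as coordinates on its image. Then there is an embedded symplectic sphere $C_0\subset\op{int}(N)$ in the class $[S]$ such that:
\begin{description}
\item{(a)} Near $\Sigma$, the sphere $C_0$ is holomorphic for the product structure. It meets $\Sigma$ once and transversely.
\item{(b)} There exist $i\in\{1,2\}$ and a neighborhood $U$ of $X_H$ such that $C_0\cap U=\{z_i=0\}\cap U$.
\end{description}
\end{proposition}

\begin{proof}
We proceed in four steps.

{\em Step 1.\/} We set up the degeneration. Choose $Z$ as in Lemma~\ref{lem:reeb}, inside the embedded neighborhood, with $L$ greater than the area of $S$. Let $o$ be the origin of $Z$. The radial Liouville flow identifies $Z\setminus\{o\}$ with $(-\infty,0]\times Y$, in such a way that $\omega=d(e^\rho\lambda_Y)$, where $\rho$ is the first coordinate.

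Choose an adapted $J$ on $M\setminus\{o\}$ which on $(-\infty,0]\times Y$ is invariant under translation, takes $\partial_\rho$ to the Reeb field, and preserves the contact planes. Choose it to be generic on the open set $O$ obtained from $\op{int}(N)$ by removing $Z$ and a small closed neighborhood of $\Sigma$. Then every somewhere injective finite energy curve which meets $O$ has nonnegative Fredholm index \cite{wendl}.

Let $J_n$ be an adapted structure on $M$ which equals $J$ outside $e^{-n}Z$, and which on $e^{-n}Z$ is a rescaled copy of a fixed structure on $Z$. By \S\ref{sec:setup} there is an embedded $J_n$-holomorphic sphere in the class $[S]$ through $o$, and it lies in $N$. By SFT compactness \cite{behwz}, a subsequence of these spheres converges to a connected building of genus zero. Its top level consists of $J$-holomorphic curves in $N\setminus\{o\}$, with negative ends on Reeb orbits of $Y$.

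{\em Step 2.\/} We show that the top level is a single somewhere injective curve $C$.

No component lies in $\Sigma$, since $\Sigma\not\subset N$. The spheres have intersection number $1$ with $\Sigma$. So by positivity of intersections exactly one component $C$ meets $\Sigma$, and it does so once and transversely. In particular $C$ is not multiply covered.

Any other nonconstant component would lie in $N\setminus\Sigma$, where $\omega$ is exact. Its ends converge to the point $o$, and the integral of $e^\rho\lambda_Y$ around each end tends to zero. By Stokes' theorem its $\omega$-area would be zero, which is impossible.

The spheres pass through $o$, so the building has a nonempty bottom level. Hence $C$ has $m\ge1$ negative ends. The closure of $C$ is a cycle in $N$ meeting $\Sigma$ once, so it represents $[S]$. Since $[S]\cdot[S]=0$, the curve $C$ is disjoint from the spheres $R_t$, and thus $C\subset\op{int}(N)$.

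{\em Step 3.\/} We show that $C$ is an embedded plane asymptotic to $\gamma_1$ or $\gamma_2$.

Let $\delta_1,\ldots,\delta_m$ be the orbits at the ends of $C$. Stokes' theorem gives
\[
0\le\int_{C\setminus Z}\omega+\int_{C\cap Z}d\lambda_Y=\op{area}(S)-\sum_l\int_{\delta_l}\lambda_Y,
\]
so each $\delta_l$ has action less than $L$. The curve $C$ joins $\Sigma$ to $Z$, so it meets $O$. Since $c_1([S])=2$, we obtain
\[
0\le\op{ind}(C)=(m-2)+4-\sum_lCZ(\delta_l)=2-\sum_l\left(CZ(\delta_l)-1\right).
\]
By Lemma~\ref{lem:reeb}, $m=1$ and $\delta_1=\gamma_i$ for $i=1$ or $2$.

Finally, $C$ is somewhere injective, and on compact sets it is a smooth limit of embedded $J$-holomorphic curves. A double point or critical point of $C$ would force a singularity of the approximating curves \cite{mcd91}. So $C$ is embedded.

{\em Step 4.\/} We now close up $C$ and push its nonstandard part out of $X_H$.

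Fix $\delta>0$ such that $U=\op{int}(e^{-\delta}Z)$ contains $X_H$. For $\rho\ll0$, the curve $C$ is the graph over the cylinder $\R\times\gamma_i$ of a normal section which tends to zero with its derivatives \cite{hwz96}. For large $R$, cut off this section over $[-R-1,-R]$. This gives an embedded surface $C'$ which equals $C$ outside $\{\rho<-R\}$ and equals the cylinder on $\{\rho\le-R-1\}$. On the intermediate region it converges to the cylinder in $C^1$ as $R\to\infty$.

Choose a diffeomorphism $f:(-\infty,0]\to(0,1]$ such that
\[
f(\rho)=e^\rho\mbox{ near }0,\qquad f(-R-1)=e^{-\delta},\qquad f'\ge c\mbox{ on }[-R-1,-R],
\]
where $c>0$ depends only on $\delta$. The form
\[
d(f\lambda_Y)=f'\,d\rho\wedge\lambda_Y+f\,d\lambda_Y
\]
is positive on $J$-holomorphic curves and on the cylinder. For large $R$ it is also positive on the intermediate part of $C'$. This is because there $d\rho\wedge\lambda_Y$ converges to the area form of the cylinder, while $d\lambda_Y$ converges to zero.

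The diffeomorphism $(\rho,y)\mapsto(\log f(\rho),y)$ pulls back $\omega$ to $d(f\lambda_Y)$, and it extends by the identity to $M\setminus\{o\}$. The image of $C'$ is therefore symplectic. Its intersection with $e^{-\delta}Z$ is the cone over $\gamma_i$, which is the coordinate disk $\{z_i=0\}$ with the origin removed. Adding the point $o$ gives the required sphere $C_0$.
\end{proof}

\section{Proof of the main theorem}
\label{sec:prove}

It remains to prove the ``only if'' part of Theorem~\ref{thm:main}. Suppose that $X_H$ almost embeds into $X_F$. Fix a majorant $A$ of $F$ supported in a disk $D$. We will prove \eqref{eqn:order} for a majorant $B$ of either $H$ or $H^\top$. This is enough, because one of the two alternatives then occurs for infinitely many of the pairs $(A_n,D_n)$ in \S\ref{sec:applying}. We proceed in five steps.

{\em Step 1.\/} We set up the geometry. Choose a majorant $A_0$ of $F$ supported in a disk $D_1$, a number $\eta>0$, and a radial Hamiltonian $\chi\ge0$ on $D$ which equals $1$ on $D_1$, such that
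\begin{equation}
\label{eqn:room}
A_0+\eta\chi\le A.
\end{equation}
Define $M$, $N$, and $\Sigma$ as in \S\ref{sec:setup}. The set $\op{int}(N)\setminus\Sigma$ is a neighborhood of $X_F$. Hence $\lambda X_H$ embeds into it for some $\lambda>1$.

Let $C_0$ and $U$ be given by Proposition~\ref{prop:sphere}. After possibly exchanging $z_1$ and $z_2$, and so replacing $H$ by $H^\top$, we can assume that $i=1$. Choose a majorant $B$ of $H$, and numbers $b'$ and $\epsilon'>0$, such that $B$ is supported in $D(b')$ and
\[
Q=\{\pi|z_2|^2\le b',\;\pi|z_1|^2\le B(z_2)+\epsilon'\}\subset U.
\]
Let
\[
W=\{z_2\in\op{supp}(B),\;\pi|z_1|^2\le B(z_2)\}\subset\op{int}(Q).
\]

{\em Step 2.\/} We construct a family of disjoint symplectic spheres which covers $W$, and which meets $W$ in the disks $\{z_1=\op{const}\}$.

The normal bundle of $C_0$ is trivial. Near the disk $C_0\cap Q$ we have the normal coordinate $z_1$. Near the point $C_0\cap\Sigma$ we can choose a holomorphic normal coordinate. These two disks are disjoint, so the two coordinates extend to a smooth trivialization of a tubular neighborhood of $C_0$. For small $\epsilon>0$ we obtain a smooth family of disjoint embedded symplectic spheres $C_c\subset\op{int}(N)$, for $c\in\C$ with $|c|\le\epsilon$. They are holomorphic near $\Sigma$, and
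\[
C_c\cap Q=\{z_1=c\}\cap Q.
\]

Choose $m>1$ with $\pi m^2\epsilon^2>\max B$. Let $\kappa$ be a smooth function of $(|z_1|^2,|z_2|^2)$ which equals $1$ on $W$ and has compact support in $\op{int}(Q)$. Let $\Xi:M\to M$ be the time $\log m$ flow of $\kappa$ times the Euler vector field of the $z_1$-plane. Then on $Q$,
\[
\Xi(z_1,z_2)=\left(h(|z_1|^2,|z_2|^2)\,z_1,\;z_2\right)
\]
for a positive function $h$. Moreover $\Xi(z_1/m,z_2)=(z_1,z_2)$ whenever $(z_1,z_2)\in W$.

Define $\widehat C_c=\Xi(C_c)$. Outside $Q$ this agrees with $C_c$. Inside $Q$ it is the graph of the map
\[
z_2\longmapsto h(|c|^2,|z_2|^2)\,c.
\]
This map takes values in a real line, so it pulls back the area form of the $z_1$-plane to zero. Hence $\widehat C_c$ is symplectic. By construction,
\begin{equation}
\label{eqn:vertical}
\widehat C_c\cap W=\{z_1=mc\}\cap W,
\end{equation}
and the spheres $\widehat C_c$ with $|c|<\epsilon$ cover $W$.

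{\em Step 3.\/} We extend this family to a fibration which is standard near $\Sigma$.

The compatible complex structures on a symplectic vector space which preserve a given symplectic plane form a contractible set. So there is an adapted $J$ for which all of the spheres $\widehat C_c$ are holomorphic. By \S\ref{sec:setup} they are fibers of a fibration $\Pi:M\to S'$ with symplectic fibers, and $N=\Pi^{-1}(\Delta)$.

Let $V\subset S$ be a holomorphic coordinate disk centered at $\infty$, with coordinate $v$. Choose it small enough that $A_0$ vanishes on $V$, the set $S'\times V$ misses $Q$, and $J$ is the product structure on $S'\times V$. Each sphere $S'\times\{v\}$ is holomorphic, so it meets each fiber once and transversely. Thus over $V$, the fiber $\Pi^{-1}(q)$ is the graph $x=f_q(v)$ of a holomorphic map with $f_q(0)=q$.

Let $\beta:V\to V$ be a smooth map which preserves rays and is nondecreasing along them, vanishes near $0$, and is the identity near $\partial V$. On $S'\times V$, replace $\Pi(x,v)$ by $\Pi(x,\beta(v))$. This is still a fibration, since it restricts to a diffeomorphism on each $S'\times\{v\}$. The new fibers over $V$ are the graphs $x=f_q(\beta(v))$. They are symplectic, because $f_q$ is holomorphic and $\beta$ has nonnegative Jacobian. The spheres $R_t$ and the parts of the fibers in $Q$ are unchanged. Near $\Sigma$, the map $\Pi$ is now the projection to $S'$.

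{\em Step 4.\/} We integrate the curvature.

The $\omega$-orthogonal complements of the fibers define a connection with symplectic parallel transport, and they orient the base. Near $\Sigma$ this is the standard orientation of $\Delta$. By \eqref{eqn:vertical}, along $W$ the horizontal planes are parallel to the $z_1$-plane. It follows that $c\mapsto\Pi(\widehat C_c\cap\Sigma)$ is an orientation-preserving embedding of a disk into $\op{int}(\Delta)$.

We can therefore choose polar coordinates $(r,t)\in[0,1]\times\R/\Z$ on $\Delta$ with two properties. For small $r$, the point $(r,t)$ is the image of $c=2\epsilon re^{2\pi it}$; we take this to hold for all $r\le1/2$. The fiber over $(1,t)$ is $R_t$.

Identify the central fiber with $S$ by parallel transport along the ray $t=0$ to $R_0$, followed by the coordinate $p$. Parallel transport along all of the rays then defines a map
\[
[0,1]\times\R/\Z\times S\longrightarrow N.
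\]
Let $\Omega$ be the pullback of $\omega$. It restricts to the area form $\sigma$ on each copy of $S$, and $\partial_r$ is $\Omega$-orthogonal to these copies. Hence
\[
\Omega=\sigma+\alpha\wedge dt+\theta\,dr\wedge dt,
\]
where $\alpha$ is a family of $1$-forms on $S$ vanishing at $r=0$, and $\theta$ is a function. Nondegeneracy and our orientation convention give $\theta>0$ for $r>0$. The equation $d\Omega=0$ gives $\partial_r\alpha=d_S\theta$. So
\begin{equation}
\label{eqn:curvature}
\Omega=\sigma+d\widetilde K\wedge dt,\qquad\widetilde K(r,t,p)=\int_0^r\theta(r',t,p)\,dr'.
\end{equation}

Let $K(t,p)=\widetilde K(1,t,p)>0$. This function on $\R/\Z\times S$ has the following three properties.

\begin{description}
\item{(i)} {\em For $p$ near $\infty$ we have $K(t,p)=k(t)$, where $k>0$ and $\int_0^1k\,dt=\eta$.}

Indeed, near $\Sigma$ the fibration and the symplectic form are products. There $\theta\,dr\wedge dt$ is the area form of $\Delta$, which has total area $\eta$.

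\item{(ii)} {\em The Hamiltonian $K-k$ on $D_1$ has time-one map $\phi_{A_0}$.}

By \eqref{eqn:curvature}, the characteristic foliation of $\partial N$ is directed by $\partial_t+X_K$. So the time-one map of $K$ is the return map on $R_0$. By our identification of the central fiber with $S$, this is $\phi_{A_0}$.

\item{(iii)} {\em Let $e:\op{supp}(B)\to S$ be the inclusion of the disk $W\cap\{z_1=0\}$ into the central fiber. Then $K(t,e(z_2))\ge B(z_2)$.}

To see this, suppose that $B(z_2)>0$. As long as it remains in $W$, the horizontal lift of the ray with angle $t$ starting at $(0,z_2)$ is
\[
r\longmapsto\left(2m\epsilon re^{2\pi it},\;z_2\right).
\]
Along this path $\omega=\sigma+d(\pi|z_1|^2)\wedge dt$, so $\widetilde K=\pi|z_1|^2$. By the choice of $m$, the path reaches the level $\pi|z_1|^2=B(z_2)$ at some $r<1/2$. After that $\widetilde K$ continues to increase.
\end{description}

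{\em Step 5.\/} We complete the proof.

The image of $e$ lies in $D_1$, because $W$ misses $\Sigma$ and parallel transport preserves $\Sigma$. In particular $\op{supp}(B)$ has smaller area than $D_1$. So $B$ is supported in $D$, and $e$ extends to some $g\in\Ham(D)$.

Extend $K-k$ by zero to $D$, and define
\[
K'=(K-k)+k\chi.
\]
This equals $K$ on $D_1$ and is nonnegative elsewhere. By (iii), $K'\ge B\circ g^{-1}$. The two summands of $K'$ generate commuting flows, since $\chi$ is constant on $D_1$. So by (i) and (ii), $\phi_{K'}=\phi_{A_0}\phi_{\eta\chi}$. Using \eqref{eqn:room} and Lemma~\ref{lem:order}, we conclude that
\[
\phi_A\ge\phi_{A_0+\eta\chi}=\phi_{K'}\ge\phi_{B\circ g^{-1}}=g\phi_Bg^{-1}.
\]
This is \eqref{eqn:order}, and Theorem~\ref{thm:main} is proved. \qed

\end{document}
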